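# Square vortex lattices are ground states of two-component Bose–Einstein condensates

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two repelling, rapidly rotating condensates are predicted and observed to form interlaced *square* vortex lattices. We prove this for an explicit interval of coupling ratios, with no lattice ansatz. The square pair minimizes the interaction energy among all bounded lowest-Landau-level states, and it is the only periodic minimizer up to symmetries. In the fast-rotation limit, ground states of the full trapped Gross–Pitaevskii system converge locally to square lattices. The proof is an exact sum-of-squares identity built from modular forms.

## 1. Introduction

A rotating two-component condensate minimizes

$$
E=\sum_{j=1}^2\int_{\mathbb R^2}\Big\{\frac{|\nabla u_j|^2}2+\frac{|x|^2|u_j|^2}{2\varepsilon^2}+\frac{g_j|u_j|^4}{4\varepsilon^2}-\Omega\, x^\perp\!\cdot\operatorname{Im}(\bar u_j\nabla u_j)\Big\}+\frac g{2\varepsilon^2}\int_{\mathbb R^2}|u_1|^2|u_2|^2
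$$

subject to $\|u_j\|_2=1$. Aftalion, Noris and Sourdis [1] analysed the coexistence regime $g^2<g_1g_2$. When both components occupy discs, they proved that slowly rotating ground states have no vortices. Their motivation was the phase with many vortices, where the coupling is expected to turn Abrikosov's triangular lattice into a square one. This was predicted by Mueller and Ho [2], derived formally in the Thomas–Fermi regime in [3], and observed in [4].

At fast rotation the wave functions concentrate in the lowest Landau level

$$\mathcal L=\{F(z)e^{-\pi|z|^2/2}: F\text{ entire}\}.$$

After each component is normalized to mean density one, the interaction energy density is proportional to

$$W(u)=(1+\delta)|u_1|^4+(1-\delta)|u_2|^4+2\alpha|u_1|^2|u_2|^2 .$$

For equal populations and $g_1=g_2$, one has $\delta=0$ and $\alpha=g/g_1$.

### Previous results

* **Within the lattice ansatz.** Suppose $\delta=0$ and both components have one vortex per cell of the same lattice. Luo and Wei [5, 6] solved this finite-dimensional problem completely and confirmed the Mueller–Ho diagram. The square is optimal in that class for $0.3732\ldots\le\alpha\le0.9256\ldots$
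* **Without an ansatz, for one component** (equivalently, $\alpha=0$). Di Fratta and Slastikov [7] proved that the triangular lattice has the least energy and obtained the resulting Thomas–Fermi limit. They used OpenAI's sharp Gaussian minorants [8]. Cheng [9] obtained the bound independently and studied equality and stability on tori.

To my knowledge, the unrestricted minimum was not known for any coupling $0<\alpha<1$.

### New results

The magnetic translations $M_au(z)=e^{i\pi\operatorname{Im}(z\bar a)}u(z-a)$ preserve $\mathcal L$. Let $\sigma$ be the Weierstrass sigma function of $\mathbb Z[i]$, and set

$$U_1=C_0\,\sigma(z)e^{-\pi|z|^2/2},\qquad U_2=M_{z_0}U_1,\qquad z_0=\tfrac{1+i}2,$$

where $C_0>0$ gives the periodic function $|U_1|^2$ mean one. Let $\mathcal S$ be the set of *square pairs*, obtained from $(U_1,U_2)$ by a common rotation, a common magnetic translation and two constant phases. It is compact for locally uniform convergence.

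The Fourier coefficient of $|U_1|^2$ at $k\in\mathbb Z^2$ classically has modulus $e^{-\pi|k|^2/2}$. That of $|U_2|^2$ differs by the factor $(-1)^{k_1+k_2}$. Hence on $\mathcal S$ the mean of $W$ is

$$K_\alpha=(2+\sqrt2\,\alpha)\beta,\qquad \beta=\sum_{k\in\mathbb Z^2}e^{-\pi|k|^2}=1.18034\ldots$$

Write $\mathbb D(a,r)$ for a disc and $\langle\cdot\rangle_r$ for the average over $\mathbb D(0,r)$.

**Theorem 1.** *There is $\delta_0>0$ such that the following holds whenever*

$$\tfrac23\le\alpha\le\tfrac{17}{20},\qquad|\delta|\le\delta_0 .$$

*Let $u_1,u_2\in\mathcal L$ be bounded, with $\langle|u_j|^2\rangle_r\to1$ as $r\to\infty$.*

1. *$\liminf_{r\to\infty}\langle W(u)\rangle_r\ge K_\alpha$.*
2. *If $\langle W(u)\rangle_r\to K_\alpha$, then for all $r_0,\epsilon>0$ the set of $a$ with $\inf_{V\in\mathcal S}\|u-V\|_{L^\infty(\mathbb D(a,r_0))}>\epsilon$ has density zero.*
3. *If $|u_1|,|u_2|$ are periodic under a common lattice, of any size and shape, then equality holds in part 1 if and only if $u\in\mathcal S$.*

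For the trapped problem, put

$$\nu=\frac{\pi}{\varepsilon^2\Omega}\sqrt{\frac{g_1(1-\varepsilon^2\Omega^2)}2},\qquad h=\varepsilon\sqrt{\frac{2\nu}{g_1}},\qquad u_j(x)=h\sqrt{\frac\Omega\pi}\;\psi_j\Big(\sqrt{\frac\Omega\pi}\,x\Big).$$

**Theorem 2.** *Fix $g_1=g_2>0$ and $g=\alpha g_1$, with $\frac23\le\alpha\le\frac{17}{20}$. Let $0<\varepsilon\le1$ and $\Omega<1/\varepsilon$ vary so that $(1-\varepsilon\Omega)/\varepsilon^2\to0$; thus $\nu,h\to0$. Put $r_*^2=\sqrt{2K_\alpha/\pi}$ and $\varrho_*(y)=(r_*^2-|y|^2)_+/K_\alpha$. Then*

$$\min E=2\Omega+\frac{2\Omega\nu}{3\pi}\big(r_*^2+o(1)\big).$$

*For any minimizers, $|\psi_j(\cdot/h)|^2\rightharpoonup\varrho_*$ in $L^2$. Moreover, for every $r_0>0$,*

$$\inf_{V\in\mathcal S}\big\|\psi-\sqrt{\varrho_*(y)}\,V\big\|_{L^2(\mathbb D(y/h,r_0))}\longrightarrow0\quad\text{in measure on }\{|y|<r_*\}.$$

Our interval covers about a third of the square window of the lattice ansatz. The rest of that window remains open, as does the many-vortex regime at slower rotation.

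### Method

We use a linear programming bound in the spirit of Cohn and Kumar [10]. As in [7, 9], it is applied to Fourier-dual correlation functions (see also [11]). The auxiliary functions come from a vector-valued version of the contour method of Viazovska and her collaborators [12, 13].

By itself this construction gives positive kernels only at $\alpha=1/\sqrt2$. The further ingredient is that a square pair has no interspecies pairs of relative angular momentum 2 or 3. Adding these two nonnegative Haldane pair amplitudes to the identity opens up an interval of $\alpha$. Their vanishing is also a system of ordinary differential equations, which gives rigidity.

The proof does not use [5–9]. Its only numerical input is the value of $L:=\log2=0.69314718056\ldots$

## 2. Correlations and the modular coordinate

In Sections 2–5, $u_1,u_2\in\mathcal L\cap L^2$. We use $\hat f(k)=\int fe^{-2\pi ik\cdot z}$ and write $n=|k|^2$. Define the continuous functions

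$$A_{jl}=e^{\pi n/2}\,\widehat{u_j\bar u_l},\qquad A_\pm=\tfrac12(A_{11}\pm A_{22}),\qquad P_\pm=|A_\pm|^2,\qquad P_0=|A_{12}|^2 .$$

Using the orthonormal functions $\varphi_m(w)=\sqrt{\pi^m/m!}\,w^me^{-\pi|w|^2/2}$, expand

$$u_j(z_1)u_l(z_2)=\sum_{m\ge0}B_m^{jl}\Big(\frac{z_1+z_2}{\sqrt2}\Big)\varphi_m\Big(\frac{z_1-z_2}{\sqrt2}\Big),\qquad B_m:=B_m^{12}.$$

Then $B_m^{lj}=(-1)^mB_m^{jl}$. For $t>1$ and $\zeta=\frac{t-1}{t+1}$,

$$
\begin{aligned}
\int e^{-\pi tn}A_{jj}\overline{A_{ll}}\,dk&=\frac1{1+t}\sum_m\zeta^m\|B_m^{jl}\|_2^2,\\
\int e^{-\pi tn}|A_{jl}|^2\,dk&=\frac1{1+t}\sum_m(-\zeta)^m\|B_m^{jl}\|_2^2 .
\end{aligned}\tag{1}
$$

Indeed, Plancherel's theorem turns each left side into a double integral with kernel $(t-1)^{-1}e^{-\pi|z_1-z_2|^2/(t-1)}$. This kernel is diagonal in the $\varphi_m$, with entries $\zeta^m/(1+t)$.

The right sides of (1) are bounded and holomorphic for $\operatorname{Re}t>0$. Landau's theorem on Laplace transforms of positive measures, followed by monotone convergence, gives $A_{jl}\in L^2$. So (1) holds for all $\operatorname{Re}t>0$.

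For $\operatorname{Im}\tau>0$, set

$$(\Theta_3,\Theta_4,\Theta_2)(\tau)=\int e^{i\pi\tau n}\,(P_++P_-,\;P_+-P_-,\;P_0)\,dk .$$

These functions are bounded. Since $t\mapsto1/t$ sends $\zeta$ to $-\zeta$, (1) gives

$$\Theta_3(-1/\tau)=-i\tau\,\Theta_3(\tau),\qquad\Theta_4(-1/\tau)=-i\tau\,\Theta_2(\tau).$$

The squares of the Jacobi theta functions $\theta_3,\theta_4,\theta_2$, with nome $e^{i\pi\tau}$, obey the same laws.

We use the following classical facts. The function $X=1-2\theta_2^4/\theta_3^4$ maps $\{|\operatorname{Re}\tau|<1,\ |\tau\pm\frac12|>\frac12\}$ conformally onto $\mathbb C\setminus((-\infty,-1]\cup[1,\infty))$. It sends $i\infty,i,0$ to $1,0,-1$, and the left half of the domain to $\operatorname{Im}X>0$. Moreover,

$$X(-1/\tau)=-X(\tau),\qquad X(\tau\pm1)=TX:=\frac{3-X}{1+X},\qquad \theta_3^2=\vartheta(X):={}_2F_1\big(\tfrac12,\tfrac12;1;\tfrac{1-X}2\big).$$

On the slit plane define

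$$s(X)=\Theta_3/\theta_3^2,\qquad c(X)=\Theta_4/\theta_4^2 .$$

Both are real on $(-1,1)$. The function $s$ is even, and $c(-X)=\Theta_2/\theta_2^2$. Since $\theta_3^2(i)=\beta=\sqrt2\,\theta_4^2(i)$,

$$\int W(u)=\beta\big(2s(0)+\sqrt2\,\alpha\,c(0)\big)\qquad\text{if }\delta=0.\tag2$$

As $\operatorname{Im}\tau\to\infty$, $(\operatorname{Im}\tau)\,\Theta_{3}$ and $(\operatorname{Im}\tau)\,\Theta_{4}$ tend to $P_+(0)\pm P_-(0)$. Together with the standard asymptotics of the theta functions, this gives

$$
\begin{gathered}
s\log|X-1|\text{ and }c\log|X-1|\text{ have finite real limits as }X\to1,\\
c=O(|X+1|^{-1/2})\text{ at }-1,\qquad s,c=O(|X|^{1/2})\text{ at }\infty .
\end{gathered}\tag3
$$

For $Y>1$, define the decreasing function $t=t(Y)$ by $X(it)=TY$. The boundary point $Y+i0$ corresponds to $\tau=it-1$. This shift exchanges $\theta_3^2$ with $\theta_4^2$ and multiplies $\theta_2^2$ by $-i$. Therefore, with all theta functions evaluated at $it$,

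$$
\begin{aligned}
\Delta_3&:=s(TY)-\operatorname{Re}c(Y+i0)=\theta_3^{-2}\!\int e^{-\pi tn}\big[(1-\cos\pi n)P_++(1+\cos\pi n)P_-\big],\\
\Delta_4&:=c(TY)-\operatorname{Re}s(Y+i0)=\theta_4^{-2}\!\int e^{-\pi tn}\big[(1-\cos\pi n)P_+-(1+\cos\pi n)P_-\big],\\
\Delta_2&:=c(-TY)-\operatorname{Re}c(-Y+i0)=\theta_2^{-2}\!\int e^{-\pi tn}(1-\sin\pi n)P_0 .
\end{aligned}\tag4
$$

Here $\theta_4^2/\theta_3^2=\sqrt{2/(Y+1)}$ and $\theta_4^2/\theta_2^2=\sqrt{2/(Y-1)}$.

For a power series $f=\sum f_jx^j$, put

$$\mathcal J_2f=f_2+\tfrac12f_1,\qquad\mathcal J_3f=f_3+\tfrac12f_2-\tfrac14f_1 .$$

**Lemma 3.** *For $m=2,3$, $\mathcal J_mc$ is a positive absolute constant times $\|B_m\|_2^2$.*

*Proof.* The equation $(1-X^2)\vartheta''-2X\vartheta'=\vartheta/4$ gives

$$\vartheta=\beta(1+\tfrac18X^2)-\beta'(X+\tfrac38X^3)+O(X^4),\qquad\beta'>0 .$$

For $\tau=it$ we have $t=\vartheta(-X)/\vartheta(X)$. Hence $\zeta=(\beta'/\beta)Z+O(X^4)$, where $Z=X+X^3/4$. By (1),

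$$\sum_m\|B_m\|_2^2\,\zeta^m=\sqrt{\tfrac{1+X}2}\,\big(\vartheta(X)+\vartheta(-X)\big)\,c(X)=\sqrt2\,\beta\big(1+\tfrac12X+\tfrac18X^3\big)c(X)+O(X^4).$$

The coefficients of $Z^2$ and $Z^3$ on the right are $\sqrt2\beta\,\mathcal J_2c$ and $\sqrt2\beta\,\mathcal J_3c$. ∎

## 3. A contour identity

Put

$$RX=-T(-X)=\frac{X+3}{X-1},\qquad\ell(y)=\log\Big|\frac{y+1}{y-1}\Big|,$$

$$\Lambda(X)=\int_{-1}^1\frac{dv}{X-v},\qquad G_y(X)=\frac{\ell(y)-\Lambda(X)}{X-y}.$$

The maps $T,R$ are involutions, $TRx=-Tx$, and

$$\ell(y)=\ell(Ty)+\ell(Ry).\tag5$$

On the real axis, $\Lambda=\ell$ outside $[-1,1]$, and $\Lambda(y+i0)=\ell(y)-i\pi$ inside.

For $x\in(-1,1)$ or $x=3$, let $m_x=-\ell(x)-\ell(Rx)$ and

$$\eta^x=G_x+G_{Rx}+\frac{\Lambda+m_x}{X-1},\qquad \xi^x=G_{Tx}+G_{-Tx}+\frac{\Lambda+m_x}{X-1}+\frac{\Lambda-m_x}{X+1}.$$

Both are holomorphic off $[-1,1]$ and are $O(X^{-2})$ at infinity. The function $\xi^x$ is even.

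**Lemma 4.**

$$\int_1^\infty\big[\eta^x(Y)\Delta_3+\xi^x(Y)\Delta_4+\eta^x(-Y)\Delta_2\big]dY=\begin{cases}\pi^2c(x),&|x|<1,\\ \pi^2s(0),&x=3.\end{cases}$$

*Proof.* On the real axis, write $\eta,\xi$ for the real parts of $\eta^x,\xi^x$. They are obtained by replacing $\Lambda$ with $\ell$. We claim that

$$\xi(y)=T'(y)\eta(Ty)+R'(y)\eta(-Ry),\qquad\eta(y)=T'(y)\xi(Ty)+R'(y)\eta(Ry).\tag6$$

Write $\eta\,dy=-\ell f+r$ and $\xi\,dy=-\ell\tilde f+\tilde r$, where $f,\tilde f,r,\tilde r$ are rational differentials with simple poles. Such differentials are determined by their residues.

The residues of $f$ are $1,1,-1,-1$ at $x,Rx,1,\infty$. Those of $\tilde f$ are the same numbers at $Tx,-Tx,1,-1$. Thus $R^*f=f$ and $T^*f=(-R)^*f=\tilde f$, so the logarithmic terms in (6) agree by (5).

At a pole $p\notin\{\pm1,\infty\}$, the residues of $r,\tilde r$ are $\ell(p)$ times those of $f,\tilde f$. These also agree by (5). At $(1,-1,\infty)$ the residues are

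$$r,\ T^*r:(m_x,0,0),\qquad\tilde r:(m_x,-m_x,0),\qquad(-R)^*r:(0,m_x,0),$$

$$T^*\tilde r:(m_x,0,-m_x),\qquad R^*r:(0,0,m_x).$$

Hence $\tilde r=T^*r-(-R)^*r$ and $r=T^*\tilde r+R^*r$. This proves (6).

Now apply Cauchy's theorem to $\frac12\xi^xs+\eta^xc$ in the upper half-plane and take real parts. Indent the contour by semicircles of radius $\epsilon$ at $\pm1$ and at the pole in $(-1,1)$.

By (3), the arc at infinity contributes nothing, and the arcs at $\pm1$ have purely imaginary limits. The pole has residue $i\pi c(x)$, or $i\pi s(0)$ if $x=3$. It therefore contributes $\pi^2c(x)$, or $\pi^2s(0)$.

The two exterior rays contribute

$$\int_1^\infty\big[\xi(Y)\operatorname{Re}s(Y+i0)+\eta(Y)\operatorname{Re}c(Y+i0)+\eta(-Y)\operatorname{Re}c(-Y+i0)\big]dY .$$

By (6) and the substitutions $y=\pm TY$, the interval $(-1,1)$ contributes

$$-\int_1^\infty\big[\eta(Y)s(TY)+\xi(Y)c(TY)+\eta(-Y)c(-TY)\big]dY .$$

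These two integrals are cut off at $1+\epsilon$ and at $T(1-\epsilon)=1+\epsilon+O(\epsilon^2)$, respectively. Their integrands are $O(1/\epsilon)$ there, so the mismatch tends to zero. Adding the contributions proves the lemma. ∎

Given $\mu_2,\mu_3\ge0$, define

$$b=1+\frac{1-L}{4L}(\mu_3-2\mu_2),\qquad\mathcal Jf=bf(0)-\mu_2\mathcal J_2f-\mu_3\mathcal J_3f.\tag7$$

Let $\mathcal J$ act on the variable $x$, and set

$$\eta=2\eta^3+\mathcal J\eta^x,\qquad\xi=2\xi^3+\mathcal J\xi^x,$$

$$\kappa_\pm(Y)=\sqrt{\tfrac2{Y+1}}\,\eta(Y)\pm\xi(Y),\qquad\kappa_0(Y)=\sqrt{\tfrac2{Y-1}}\,\eta(-Y).$$

Here the superscript $3$ means $x=3$. As $Y\downarrow1$, $\pi t=\ell(Y)+\log16+O(Y-1)$, and

$$\eta^x(Y)\text{ and }\xi^x(Y)\text{ both equal }\frac{\ell(Y)+m_x}{Y-1}+O(\ell),\qquad\eta^x(-Y)=O(\ell).\tag8$$

At infinity, $\theta_4^{-2}=O(Y^{1/2})$. The kernels extend holomorphically to complex $x$ near $0$, with these estimates and the decay $O(Y^{-2})$ holding uniformly.

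We may therefore insert (4) in Lemma 4, collect the coefficients of $P_\pm,P_0$, use Fubini's theorem and apply $\mathcal J$. The result is

$$2s(0)+\mathcal Jc=\int\big(p_+P_++p_-P_-+p_0P_0\big)\,dk,\tag9$$

where

$$p_\pm=(1\mp\cos\pi n)\,\mathcal I[\kappa_\pm],\qquad p_0=(1-\sin\pi n)\,\mathcal I[\kappa_0],\qquad\mathcal I[\kappa](n)=\frac1{\pi^2}\int_1^\infty\frac{\kappa\,e^{-\pi nt}}{\theta_4^2}\,dY .$$

By (8), $\mathcal I[\kappa_-]$ and $\mathcal I[\kappa_0]$ converge absolutely at $n=0$, while $\mathcal I[\kappa_+]\sim2(2+b)/(\pi n)^2$. So $p_\pm$ and $p_0$ are bounded and continuous on $[0,\infty)$, and

$$p_+(0)=2+b.\tag{10}$$

## 4. Positivity of the kernels

**Proposition 5.** *The kernels $\kappa_+,\kappa_-,\kappa_0$ are positive on $(1,\infty)$, and $Y^{5/2}\kappa_\pm$ have positive limits at infinity, in both of the following cases:*

* **Case I:** $(\mu_2,\mu_3)=(\frac25,\frac4{15})$, *so* $b=0.94097\ldots$
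* **Case II:** $(\mu_2,\mu_3)=(0,\frac{15}8)$, *so* $b=1.20751\ldots$

### Step 1: Cauchy integrals

Partial fractions give

$$\frac{X-1}{X+1}\eta^x=\frac{x-1}{x+1}G_x+\frac2{x+1}G_{Rx}+\frac{\omega(x)}{X+1},$$

$$\frac{X^2-1}4\xi^x=\frac{2(1-x)}{(1+x)^2}(G_{Tx}+G_{-Tx})+\omega(x),$$

where $\omega(x)=\big((1-x)\ell(x)-2\ell(Rx)\big)/(1+x)$. We have $\omega(3)=-L$ and $\omega(x)=(2L-x^2+O(x^4))/(1+x)$. The choice of $b$ in (7) says exactly that $2\omega(3)+\mathcal J\omega=0$.

Let f.p. denote the average of the integrals along paths passing just above and just below a pole. Put $\mathcal C[\lambda](X)=\mathrm{f.p.}\int_{-1}^1\frac{\lambda(v)}{X-v}dv$, so that $G_y=\mathcal C[\frac1{y-v}]$. Set

$$\gamma=\frac{1-v}{3+v},\qquad\bar\gamma=\frac{1+v}{3-v},$$

$$H(y)=\mathcal J\frac{1-x}{(1+x)(1-xy)}=b-\mu_2\big(y^2-\tfrac32y+1\big)-\mu_3\big(y^3-\tfrac32y^2+\tfrac34y-\tfrac12\big).$$

We obtain $N:=\frac{X-1}{X+1}\eta=\mathcal C[\lambda]$ and $\tilde N:=\frac{X^2-1}4\xi=\mathcal C[\tilde\lambda]$, with

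$$\lambda=\frac2{3-v}+\frac{H(1/v)}v-\frac{2H(-\gamma)}{3+v},\qquad\tilde\lambda=\frac1v+\frac{2H(\bar\gamma)}{3-v}-\frac{2H(\gamma)}{3+v}.$$

We shall show that the following three functions are positive for $Y>1$:

$$N_1=\tilde N(Y),\qquad N_2=N(-Y),\qquad N_3=\frac34N(Y)+\frac{N(Y)-\tilde N(Y)}{Y-1}.$$

This is enough for positivity of the kernels. First, $N_2>0$ gives $\kappa_0>0$. Next, $N_1,N_3>0$ give $\frac{3Y+1}4N>\tilde N>0$. Since $(\frac{Y+1}2)^{3/2}\ge\frac{3Y+1}4$,

$$\kappa_\pm=\frac4{Y^2-1}\Big[\Big(\frac{Y+1}2\Big)^{3/2}N\pm\tilde N\Big]>0.\tag{11}$$

We have $\lambda(1)=\tilde\lambda(1)$, and $N-\tilde N\to0$ as $Y\downarrow1$ by (8). Hence $\frac{N-\tilde N}{Y-1}=\mathcal C\big[\frac{\tilde\lambda-\lambda}{1-v}\big]$. Each $N_j$ is $O(Y^{-2})$, because $\eta$ is and $\tilde\lambda$ is odd. It follows that

$$Y^2N_j=\mathrm{f.p.}\int_{-1}^1\frac{\phi_j(v)}{1-v/Y}\,dv,\tag{12}$$

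where

$$\phi_1=1+\frac{2vH(\bar\gamma)}{3-v}-\frac{2vH(\gamma)}{3+v},\qquad\phi_2=H(-1/v)-\frac{2v}{3+v}+\frac{2vH(-\bar\gamma)}{3-v},$$

$$\phi_3(v)=\frac34\phi_2(-v)+\frac{\phi_1(v)-\phi_2(-v)}{1-v}.$$

Write $H(-y)=\sum_{j=0}^3a_jy^j$. The coefficients $(a_0,a_1,a_2,a_3)$ are

$$\text{I: }\big(0.674307\ldots,\,-\tfrac25,\,0,\,\tfrac4{15}\big),\qquad\text{II: }\big(2.145013\ldots,\,\tfrac{45}{32},\,\tfrac{45}{16},\,\tfrac{15}8\big).$$

In both cases $H$ is positive on $[0,1]$, with oscillation less than $\frac12$. The function $\phi_1$ is even, and for $0\le v\le1$,

$$\phi_1\ge1+\frac{2v}{3+v}\big(H(\bar\gamma)-H(\gamma)\big)>0 .$$

Thus $N_1>0$.

### Step 2: reduction to four moments

Call a function *admissible* if it is the sum of a nonnegative function on $[-1,1]\setminus\{0\}$ and an odd function that is nonnegative on $(0,1]$. If $\phi$ is admissible and has a pole of order at most three at $0$, then

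$$\mathrm{f.p.}\int_{-1}^1\frac{\phi\,dv}{1-v/Y}\ \ge\ \sum_{m=0}^3Y^{-m}\;\mathrm{f.p.}\int_{-1}^1v^m\phi\,dv .\tag{13}$$

Indeed, the difference is the ordinary integral $Y^{-4}\int\frac{v^4\phi}{1-v/Y}\,dv$, which is nonnegative. We check that $\phi_2$ and $\phi_3$ are admissible.

*The function $\phi_2$ in Case I.* Remove the odd function $\frac2{15}v^{-3}(1-v^2)(2-v^2)$. What remains is

$$a_0-\frac{2v}{15}-\frac{2v}{3+v}+\frac{2v}{3-v}H(-\bar\gamma),\qquad\text{with }0\le H(-\bar\gamma)\le a_0 .$$

This is at least $a_0-\frac2{15}-\frac12>0$ for $v\ge0$, and at least $a_0/2$ for $v\le0$.

*The function $\phi_2$ in Case II.* Remove $a_1v^{-1}+a_3v^{-3}$. Since $0\le H(-\bar\gamma)\le8.3$, what remains is at least $a_0+a_2-4.15>0$.

*The function $\phi_3$.* Partial fractions give $\phi_3=\frac{\mu_3}{4v^3}+\Gamma_0+\mu_2\Gamma_2+\mu_3\Gamma_3$, where

$$
\begin{aligned}
\Gamma_0&=\tfrac34+\tfrac{3v^2}{9-v^2}-(b-1)\Big[\tfrac14+\tfrac v{3-v}+\tfrac{3v}{2(3+v)}\Big],\\
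\Gamma_2&=\tfrac14\big(v^{-2}+\tfrac52v^{-1}-1\big)+\tfrac v{3-v}\big(\bar\gamma^2+\tfrac12\bar\gamma\big)+\tfrac{3v}{2(3+v)}\big(\gamma^2+\tfrac12\gamma\big),\\
\Gamma_3&=\tfrac14\big(\tfrac52v^{-2}-\tfrac54v^{-1}+\tfrac12\big)+\tfrac v{3-v}\big(\bar\gamma^3+\tfrac12\bar\gamma^2-\tfrac14\bar\gamma\big)-\tfrac v{2(3+v)}\big(\gamma^3+\tfrac52\gamma^2+\tfrac34\gamma\big).
\end{aligned}
$$

For $v\ge0$ we have $0\le\gamma\le\frac13\le\bar\gamma\le1$, and for $v\le0$ the roles of $\gamma,\bar\gamma$ are reversed. Estimating term by term,

$$\Gamma_0\ge\tfrac34-\tfrac98|b-1|,\qquad\Gamma_2\ge-\tfrac{41}{64}-\tfrac5{72}-\tfrac98>-1.84,\qquad\Gamma_3\ge\tfrac7{16}-\tfrac1{432}-\tfrac{61}{864}>0.36 .$$

In Case I, $\Gamma_0+\mu_2\Gamma_2+\mu_3\Gamma_3>0.68-0.736+0.096>0$. In Case II, $\mu_2=0$ and $\Gamma_0,\Gamma_3>0$. So $\phi_3$ is admissible in both cases.

### Step 3: the moments

Let $\iota_k=\mathrm{f.p.}\int_{-1}^1v^k\,dv$. This equals $2/(k+1)$ for even $k\in\mathbb Z$ and $0$ for odd $k$. The elementary integrals $I_{k,j}=\int_{-1}^1\frac{2v^k\gamma^j}{3+v}dv$ are as follows.

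| | $j=0$ | $j=1$ | $j=2$ | $j=3$ |
|---|---|---|---|---|
| $k=0$ | $2L$ | $2-2L$ | $2L-1$ | $\frac53-2L$ |
| $k=1$ | $4-6L$ | $14L-10$ | $15-22L$ | $30L-21$ |
| $k=2$ | $18L-12$ | $46-66L$ | $146L-101$ | $179-258L$ |
| $k=3$ | $\frac{112}3-54L$ | $270L-\frac{562}3$ | $\frac{1609}3-774L$ | $1694L-\frac{3523}3$ |
| $k=4$ | $162L-112$ | $\frac{2134}3-1026L$ | $3618L-\frac{7523}3$ | $6567-9474L$ |

The first row generates the others through

$$I_{k+1,0}=2\iota_k-3I_{k,0},\qquad I_{k+1,j+1}=I_{k,j}-I_{k+1,j}-3I_{k,j+1}.$$

Let $\tilde d_m,d_m,q_m$ be the $m$-th finite-part moments of $\phi_1,\phi_2,\phi_3$. The odd moments $\tilde d_m$ vanish, and

$$\tilde d_m=\iota_m-2\sum_j(-1)^ja_jI_{m+1,j}\quad(m\text{ even}),$$

$$d_m=-I_{m+1,0}+\sum_ja_j\big(\iota_{m-j}-(-1)^mI_{m+1,j}\big).$$

Expanding the definition of $N_3$ in powers of $1/Y$ gives

$$q_m=\tfrac34(-1)^md_m+\sum_{l<m}\big((-1)^ld_l-\tilde d_l\big).$$

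Substitution yields the following values, each within $10^{-4}$.

| | Case I | Case II |
|---|---|---|
| $\tilde d_0,\tilde d_2$ | $2.3414,\ 0.8681$ | $2.4803,\ 0.9468$ |
| $d_0,\dots,d_3$ | $1.5511,\ -1.5447,\ 0.5757,\ 0.1395$ | $0.6673,\ 0.8392,\ 8.3406,\ 5.8755$ |
| $q_0,\dots,q_3$ | $1.1633,\ 0.3682,\ 1.1862,\ 0.3574$ | $0.5005,\ -2.4423,\ 3.6033,\ 0.3350$ |

Only two entries are negative. In Case I we have $d_0+d_1>0$, and in Case II we have $q_1^2<4q_0q_2$. So all four cubic polynomials in $1/Y$ given by (13) are positive for $Y>1$. Hence $N_2,N_3>0$.

Finally, (11) and (12) give $Y^{5/2}\kappa_\pm\to\sqrt2\,d_0>0$. This proves Proposition 5. ∎

*Remark.* For $\mu_2=\mu_3=0$, which corresponds to $\alpha=1/\sqrt2$, each $\phi_j$ is a positive multiple of $\frac{3+v^2}{9-v^2}$.

## 5. The energy inequality

**Proposition 6.** *There is $\delta_0>0$ such that, for $\frac23\le\alpha\le\frac{17}{20}$, $|\delta|\le\delta_0$ and all $u_1,u_2\in\mathcal L\cap L^2$,*

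$$\int W(u)\ge\int_{|k|\le1/2}\Phi_k\big(\widehat{|u_1|^2},\widehat{|u_2|^2}\big)\,dk+c_*\big(\|B_2\|_2^2+\|B_3\|_2^2\big).\tag{14}$$

*Here $c_*>0$, and $\Phi_k$ is a continuous family of positive definite Hermitian forms with $\Phi_0(1,1)=K_\alpha$. Neither depends on $u$. If $\delta=0$, then $\Phi_0$ is symmetric in its two entries.*

*Proof.* The number $b=\sqrt2\alpha\in[0.9428,1.2021]$ lies strictly between the two values in Proposition 5. All kernels are affine in $(\mu_2,\mu_3)$. A convex combination of Cases I and II therefore realizes this $b$, with positive kernels and with both $\mu_2,\mu_3>0$.

For $\delta=0$, (2) and (9) give the exact identity

$$\frac1\beta\int W(u)=\int\big(p_+|A_+|^2+p_-|A_-|^2+p_0|A_{12}|^2\big)dk+\mu_2\mathcal J_2c+\mu_3\mathcal J_3c.\tag{15}$$

All the multipliers are nonnegative, and $p_\pm>0$ for $n\le\frac12$. Lemma 3 and (10) now give (14).

For $\delta\ne0$, define $s_*$ like $s$, with $P_++P_-$ replaced by $|A_{11}|^2-|A_{22}|^2=4\operatorname{Re}(A_+\bar A_-)$. By (1) it is even, and it satisfies the same bounds (3) as $s$.

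Integrate $s_*(X)/(X(1-X^2))$ around the upper half-plane and take imaginary parts. The arcs at $\pm1$ and $\infty$ contribute nothing, so

$$s_*(0)=-\frac2\pi\int_1^\infty\kappa_*(Y)\operatorname{Im}s_*(Y+i0)\,dY,\qquad\kappa_*=\frac1{Y(Y^2-1)}.$$

Consequently

$$\frac1\beta\int\big(|u_1|^4-|u_2|^4\big)=\int p_*\operatorname{Re}(A_+\bar A_-)\,dk,\qquad p_*=8\pi\sin(\pi n)\,\mathcal I[\kappa_*].\tag{16}$$

The function $p_*$ is continuous on $[0,\infty)$.

We claim that $p_*^2\le Cp_+p_-$, uniformly in $\alpha$. This is clear for $n\le\frac12$. For $n\ge\frac12$, it suffices to show $\mathcal I[\kappa_*]\le C\,\mathcal I[\kappa_\pm]$, because $(1-\cos\pi n)(1+\cos\pi n)=\sin^2\pi n$.

On $[2,\infty)$ we have $\kappa_*\le C\kappa_\pm$ by Proposition 5. The interval $(1,2)$ contributes at most $Ce^{-\pi nt(2)}$ to $\mathcal I[\kappa_*]$. This is bounded by a constant times the contribution of $(2,3)$ to $\mathcal I[\kappa_\pm]$, which proves the claim.

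Add $\delta$ times (16) to (15). For small $|\delta|$, the resulting form in $(A_+,A_-)$ is at least $\frac12(p_+|A_+|^2+p_-|A_-|^2)$. This gives (14). ∎

## 6. Rigidity

Write $u_j=F_je^{-\pi|z|^2/2}$, and introduce the Hirota derivatives

$$D^m(z)=\partial_y^m\big[F_1(z+y)F_2(z-y)\big]_{y=0}.$$

By the definition of $B_m$, $|B_m(\sqrt2z)|$ is a positive constant times $e^{-\pi|z|^2}|D^m(z)|$. A common magnetic translation of the pair simply translates this function.

Fix a Schwartz function $\chi\ge0$ with $\int\chi=1$, which is positive on $\overline{\mathbb D(0,2)}$ and has $\hat\chi$ supported in $\{|k|\le\frac12\}$. The sub-mean-value inequality gives

$$|u(z)|^2\le C\,(\chi*|u|^2)(z')\qquad\text{for }u\in\mathcal L,\ |z-z'|\le1.\tag{17}$$

**Lemma 7.** *If $u_1,u_2\in\mathcal L$ satisfy $D^2=D^3=0$ and $\chi*|u_j|^2\equiv1$, then $u\in\mathcal S$.*

*Proof.* Put $\varphi=(\log(F_1/F_2))'$. The equations $D^2=D^3=0$ are equivalent to

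$$(\log F_1F_2)''=-\varphi^2,\qquad\varphi''=2\varphi^3.\tag{18}$$

We first check that the square pair solves (18). In terms of the Weierstrass functions of $\mathbb Z[i]$, it has

$$\varphi_\square=\zeta_W(z)-\zeta_W(z-z_0)-\pi\bar z_0,\qquad(\log F_1F_2)''=-\wp(z)-\wp(z-z_0).$$

Recall that $\zeta_W(z_0)=\pi\bar z_0$ and $\wp(z_0)=\wp'(z_0)=0$. Hence $\varphi_\square=z^{-1}+O(z^3)$ and $\varphi_\square(z+z_0)=-\varphi_\square(z)$. In each equation of (18), the difference of the two sides is then an entire elliptic function vanishing at $0$. It is therefore zero.

Now let $u$ be as in the lemma. By (17), each $u_j$ is bounded. Since $\chi*|u_j|^2\equiv1$, it cannot tend to zero at infinity in a sector.

If $F_1$ had no zero, $\log|u_1|$ would be a quadratic polynomial with Laplacian $-2\pi$, and $u_1$ would decay in a sector. So after a magnetic translation we may assume $F_1(0)=0$.

Let $n_j$ be the order of $F_j$ at $0$. The leading poles in (18) give $n_1+n_2=(n_1-n_2)^2$ and $(n_1-n_2)^3=n_1-n_2$. Thus $(n_1,n_2)=(1,0)$.

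The second equation in (18) integrates to $\varphi'^2=\varphi^4+C$. So $w=1/\varphi$ is the unique local solution of

$$w'=\sqrt{1+Cw^4},\qquad w(0)=0,\qquad w'(0)=1 .$$

The constant $C_\square$ of the square pair is nonzero, since $\varphi_\square\ne1/z$. If $C=0$, then $F_1$ is a multiple of $ze^{pz}$ and $u_1$ decays, which is impossible. Hence $\varphi(z)=\kappa\varphi_\square(\kappa z)$, where $\kappa^4=C/C_\square$.

The first equation in (18) now gives constants $C_j,p$ such that

$$u_j(z)=C_j\,e^{pz+\pi(|\kappa|^2-1)|z|^2/2}\,U_j(\kappa z).$$

Boundedness and the absence of decay force $|\kappa|=1$ and $p=0$. The normalization gives $|C_j|=1$. ∎

**Proposition 8.** *Let $\alpha,\delta$ be as in Proposition 6, and let $h\to0$. Suppose that $v^h_j\in\mathcal L\cap L^2$ and $\varrho_j^h:=|v_j^h(\cdot/h)|^2\rightharpoonup\varrho_j$ in $L^2$. Then*

$$\liminf h^2\int W(v^h)\ge\int\Phi_0(\varrho_1,\varrho_2)\,dy.\tag{19}$$

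*Suppose also that $\varrho_1=\varrho_2=\varrho$ has compact support and $h^2\int W(v^h)\to K_\alpha\int\varrho^2$. Then, for every $r_0>0$,*

$$\inf_{V\in\mathcal S}\big\|v^h-\sqrt{\varrho(y)}\,V\big\|_{L^\infty(\mathbb D(y/h,r_0))}\to0\quad\text{in measure on }\{\varrho>0\}.$$

*Proof.* Regard $\Phi_k$ as a matrix. Rescaling (14) gives

$$h^2\int W(v^h)\ge\big\|\mathbf 1_{|hk|\le1/2}\,\Phi_{hk}^{1/2}(\hat\varrho_1^h,\hat\varrho^h_2)\big\|_2^2+c_*h^2\big(\|B_2\|_2^2+\|B_3\|_2^2\big).$$

The function inside the first norm converges weakly to $\Phi_0^{1/2}(\hat\varrho_1,\hat\varrho_2)$. This proves (19).

Under the additional hypothesis, the convergence is strong and $h\|B_m\|_2\to0$ for $m=2,3$. Multiplying by the uniformly bounded matrices $\hat\chi(hk)\Phi_{hk}^{-1/2}$ shows that $(\chi*|v_j^h|^2)(\cdot/h)\to\varrho$ in $L^2$.

By continuity of translations in $L^2$, the function

$$e_h(y)=\int\Big\{\sum_{j=1,2}\big|(\chi*|v_j^h|^2)(y/h+z)-\varrho(y)\big|^2+\sum_{m=2,3}\big|B_m\big(\sqrt2(y/h+z)\big)\big|^2\Big\}\frac{dz}{(1+|z|)^3}$$

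tends to zero in $L^1(dy)$. Every subsequence therefore has a further subsequence along which $e_h(y)\to0$ for almost every $y$.

Fix such a $y$ with $\varrho(y)>0$. By (17), $|M_{-y/h}v_j^h(z)|^4\le C(1+|z|)^3$. Montel's theorem makes the translated pairs precompact for locally uniform convergence. Every limit $u$ satisfies $D^2=D^3=0$, and $\chi*|u_j|^2\equiv\varrho(y)$ by dominated convergence. Lemma 7 gives $u\in\sqrt{\varrho(y)}\,\mathcal S$. Since $\mathcal S$ is invariant under magnetic translations, the claim follows. ∎

## 7. Proofs of the theorems

Let $\Pi$ be the orthogonal projection onto $\mathcal L\cap L^2$. Its kernel has modulus $e^{-\pi|z-z'|^2/2}$. So $\Pi$ is bounded on every $L^p$, and it reproduces the bounded elements of $\mathcal L$.

### Proof of Theorem 1

Put $h=1/r$ and $v^h=\Pi(\mathbf 1_{\mathbb D(0,r)}u)$. Then

$$|v^h-\mathbf 1_{\mathbb D(0,r)}u|\le Ce^{-(|z|-r)^2},\qquad h^2\int W(v^h)=\pi\langle W(u)\rangle_r+O(h).$$

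Every weak limit $\varrho_j$ of the rescaled densities is supported in the unit disc and has mean one there. By Jensen's inequality, $\int\Phi_0(\varrho_1,\varrho_2)\ge\pi K_\alpha$, with equality only if $\varrho_1=\varrho_2=1$ on the disc. Proposition 8 gives parts 1 and 2.

For part 3, suppose equality holds. The function

$$a\longmapsto\inf_{V\in\mathcal S}\sum_j\big\||u_j|-|V_j|\big\|_{L^\infty(\mathbb D(a,1))}$$

is periodic, so by part 2 it vanishes almost everywhere. By compactness of $\mathcal S$, there is $V\in\mathcal S$ with $|u_j|=|V_j|$ on some disc. The meromorphic functions $u_j/V_j$ are then constants of modulus one, so $u\in\mathcal S$. The converse was computed in the introduction. ∎

### Proof of Theorem 2

Minimizers exist by the direct method, since $\varepsilon\Omega<1$. Completing the square and rescaling gives $E=2\Omega+\frac{\nu\Omega}{2\pi}h^2\mathcal E$, where $\|\psi_j\|_2^2=h^{-2}$ and

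$$\mathcal E(\psi)=\frac1\nu\sum_j\langle\psi_j,\mathcal H\psi_j\rangle+\int\big(h^2|z|^2|\psi|^2+W(\psi)\big),\qquad\mathcal H=-(\nabla-i\pi z^\perp)^2-2\pi .$$

Here $\delta=0$. The operator $\mathcal H$ has kernel $\mathcal L\cap L^2$ and satisfies $\mathcal H\ge4\pi(1-\Pi)$.

Among probability densities, $\int(2|y|^2\varrho+K_\alpha\varrho^2)$ has the unique minimizer $\varrho_*$, and its minimum is $\frac43r_*^2$.

**Upper bound.** We use the standard projected trial states (compare [14]). For real $f\in C_c^\infty$ with $\int f^2=1$, take $\Pi(f(h\,\cdot)U_j)$. This differs from $f(h\,\cdot)U_j$ by $O(h)$ uniformly, and it has Gaussian decay away from $h^{-1}\operatorname{supp}f$. After normalizing the masses, periodic averaging gives

$$h^2\mathcal E\to\int\big(2|y|^2f^2+K_\alpha f^4\big).$$

Letting $f^2$ approach $\varrho_*$ yields $\limsup h^2\min\mathcal E\le\frac43r_*^2$.

**Projection of a minimizer.** Let $\psi$ be a minimizer and $v=\Pi\psi$. The upper bound gives

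$$\|\psi-v\|_2^2\le C\nu h^{-2},\qquad\|\psi\|_4^4+\|v\|_4^4\le Ch^{-2}.\tag{20}$$

The Euler–Lagrange equations are

$$\nu^{-1}\mathcal H\psi_j+\big(h^2|z|^2+2|\psi_j|^2+2\alpha|\psi_{3-j}|^2\big)\psi_j=\lambda_j\psi_j,\qquad0\le\lambda_j\le2h^2\mathcal E\le C .$$

Test them with $w^2\psi_j$, where $w=e^{-\sqrt\nu|z-a|}$. We have

$$\operatorname{Re}\langle w^2\psi_j,\mathcal H\psi_j\rangle=\langle w\psi_j,\mathcal Hw\psi_j\rangle-\int|\nabla w|^2|\psi_j|^2\ge-\nu\int w^2|\psi_j|^2 .$$

Thus $2\int w^2|\psi_j|^4\le(\lambda_j+1)\int w^2|\psi_j|^2$. By Cauchy–Schwarz, $\int w^2|\psi_j|^4\le C/\nu$, uniformly in $a$. The Gaussian kernel of $\Pi$ then gives $\|v\|_\infty\le C\nu^{-1/4}$.

The function $W=\alpha(|u_1|^2+|u_2|^2)^2+(1-\alpha)(|u_1|^4+|u_2|^4)$ is convex. Hence

$$\int W(\psi)\ge\int W(v)-C\|v\|_\infty\|v\|_4^2\|\psi-v\|_2\ge\int W(v)-C\nu^{1/4}h^{-2}.\tag{21}$$

**Lower bound and crystallization.** Along a subsequence, $|v_j(\cdot/h)|^2\rightharpoonup\varrho_j$ in $L^2$. By (20), the densities $|\psi_j(\cdot/h)|^2$ have the same weak limits. Their second moments are bounded, so $\int\varrho_j=1$. From (19) and (21),

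$$\liminf h^2\mathcal E(\psi)\ge\int\big[|y|^2(\varrho_1+\varrho_2)+\Phi_0(\varrho_1,\varrho_2)\big]dy\ge\tfrac43r_*^2 .$$

Since $\Phi_0$ is symmetric and positive definite, equality in the last step requires $\varrho_1=\varrho_2=\varrho_*$. Comparison with the upper bound proves the energy asymptotics and the convergence of the densities. It also gives $h^2\int W(v)\to K_\alpha\int\varrho_*^2$.

Proposition 8 therefore gives local convergence of $v$ to square pairs. Finally, by (20),

$$\int\|\psi-v\|^2_{L^2(\mathbb D(y/h,r_0))}\,dy=\pi r_0^2h^2\|\psi-v\|_2^2\to0,$$

so the same holds for $\psi$. ∎
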